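\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{convention}[thm]{Convention}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\E}{\mathbf E}
\newcommand{\X}{\mathbf X}
\newcommand{\B}{\mathbf B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\se}{\mathsf e}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title{Heat conduction in a Hamiltonian lattice of geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the heat equation and Fourier's law from an autonomous Hamiltonian dynamics on a lattice, in a weak coupling regime. Each site carries a particle moving on a compact manifold of negative curvature, and neighbors interact with strength $\ve$. There is no noise, thermostat or external force. If $\ve$ is below a fixed negative power of the size of the lattice, then the energy profile follows the heat equation, local equilibrium propagates, and the current between two Hamiltonian reservoirs is inversely proportional to the length of the sample. The proof views each particle as a hyperbolic system driven in a non-stationary way by all the others. We show that it loses memory, with bounds polynomial in the number of particles.
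\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
In an insulating solid, heat flows against the temperature gradient at a rate proportional to it. The atoms of the solid obey Hamilton's equations, which are deterministic and reversible. Deducing the first statement from the second is an old problem; see \cite{BLR}. Most rigorous derivations for lattices put noise into the bulk \cite{KMP,BO,GKR}.

A purely mechanical route was proposed by Gaspard and Gilbert \cite{GG} and taken up by Dolgopyat and Liverani \cite{DL}. One couples strongly chaotic cells weakly. The first step is to show that their energies follow a Markov process, and the second is to obtain the heat equation from that process. In \cite{DL} the first step is carried out for a fixed finite collection of geodesic flows in negative curvature, and the passage to the heat equation is left open. There are two obstacles. The limiting diffusion falls outside the hydrodynamic theory, as the authors point out, and the convergence comes with no control on the number of cells.

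In this paper we complete both steps, in a single limit, for another Hamiltonian of the same kind. The first obstacle is removed by the choice of the Hamiltonian, which makes the limiting diffusion solvable. For the second we rely on the following principle.
\begin{quote}
\emph{Seen from one site, the rest of the lattice is a time-dependent perturbation of an Anosov flow, and loss of memory does not depend on where the perturbation comes from.}
\end{quote}
It is suggested by the work of Stenlund \cite{St}, who proved loss of memory for slowly varying compositions of Anosov diffeomorphisms, uniformly in the sequence of maps and without any invariant measure. Our perturbation is not prescribed: it is produced by the other particles, which react to the given one. We therefore need the uniformity in a phase space of growing dimension.

The closest result on the heat equation is due to Canestrari, Liverani and Olla \cite{CLO}. They derive it for a deterministic harmonic chain under a fast chaotic force of magnetic type. That force is external, so the system is not closed. Bricmont and Kupiainen \cite{BK} proved diffusion for non-Hamiltonian coupled maps with a conserved quantity. Giardin\`a and Kurchan \cite{GK} argued heuristically that a Hamiltonian chain can reduce to a solvable process of the type that appears below. For dilute gases, fluid equations that include heat conduction have been derived from hard spheres through the Boltzmann equation \cite{BGS,DHM}. We know of no earlier derivation of the heat equation from an autonomous Hamiltonian lattice of interacting particles.

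\subsection{Structure of the paper}
Section~\ref{s:model} describes the model and states the main results, Theorems~\ref{t:heat} and~\ref{t:fourier}. Standard families are introduced in Section~\ref{s:standard}. Section~\ref{s:contrib} states the technical result behind both theorems and explains what goes into it.

In Section~\ref{s:memory} we bound the distortion of standard families under the interacting dynamics and deduce loss of memory. Section~\ref{s:main} states the Averaging Lemma and derives the theorems from it. The lemma is proved in Section~\ref{s:avg}. The appendices contain the computations that involve only the limiting process.

\subsection{Lattices of geodesic flows}\label{s:model}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $d\ge2$ with negative sectional curvature, and let $V\in C^\infty(M\times M)$ be symmetric. Let $G$ be a finite simple graph with $N$ vertices, called sites. We write $\{i,j\}$ for edges and $(i,j)$ for ordered pairs of neighbors. Site $i$ carries a point $(q_i,p_i)\in T^*M$ with $p_i\ne0$, and the Hamiltonian is
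\begin{equation}\label{e:H}
H=\sum_i|p_i|+\ve\sum_{\{i,j\}}\sqrt{|p_i|\,|p_j|}\;V(q_i,q_j).
\end{equation}
The kinetic energy is that of a massless particle. The dynamics is reversible under $p\mapsto-p$.

Let $S$ be the unit cotangent bundle, $m$ its Liouville probability measure, and $X$ the generator of the geodesic flow. Put $e_i=|p_i|$ and $\xi_i=(q_i,p_i/|p_i|)\in S$. The Liouville measure of the lattice is then a multiple of $\rho\,de\,dm^N$, where $\rho=\prod_ie_i^{d-1}$. The Hamiltonian vector field is $\X+\ve\cL_1$, with $\X=\sum_iX_i$ and
\begin{equation}\label{e:L1}
\cL_1=\sum_{(i,j)}\Big(\sqrt{e_j/e_i}\;Y_{ij}-\sqrt{e_ie_j}\;f_{ij}\,\partial_i\Big).
\end{equation}
Here $\partial_i=\partial/\partial e_i$ and $f_{ij}=X_iV(q_i,q_j)$. The $Y_{ij}$ are copies of one smooth vector field on $S\times S$, acting on $(\xi_i,\xi_j)$. We denote by $\phi^s$ the uncoupled flow, on any number of copies of $S$. A bar denotes the average over all the variables $\xi_i$. In particular $\overline{f_{ij}}=0$.

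We use one deep fact, the theorem of Liverani \cite{Li} that the geodesic flow mixes exponentially. It provides $C,\sigma>0$ such that
\begin{equation}\label{e:mix}
\big|\overline{g_1\cdot g_2\circ\phi^s}-\bar g_1\bar g_2\big|\le Ce^{-\sigma s}\|g_1\|_{C^1}\|g_2\|_{C^1},\qquad s\ge0,
\end{equation}
for functions on $S$. Averaging one variable at a time extends \eqref{e:mix} to any fixed power of $S$. Thus the Green--Kubo integral
\[
\kappa=d\int_0^\infty\overline{f_{ij}\cdot f_{ij}\circ\phi^s}\,ds
\]
converges. We make two standing assumptions, with fixed numbers $0<T_-\le T_+$.
\begin{itemize}
\item[\bf(A1)] $\kappa>0$.
\item[\bf(A2)] The initial condition has the local Gibbs law $\bP\propto\prod_ie^{-|p_i|/T_i}\,dq_i\,dp_i$, with temperatures $T_i\in[T_-,T_+]$.
\end{itemize}
The initial condition is the only source of randomness. Under $\bP$, the $\xi_i$ are independent with law $m$. They are independent of the $e_i$, which have Gamma laws with shape $d$ and mean $dT_i$.

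\begin{thm}[Heat equation]\label{t:heat}
For each $\nu\ge1$ there is $a>0$ with the following property. Let $G=\{1,\dots,L\}^\nu$ with nearest neighbor edges, let $0<\ve\le L^{-a}$, and let $T_i=T_0(i/L)$ for a Lipschitz function $T_0$ on $[0,1]^\nu$. Let $T(t,x)$ solve
\[
\partial_tT=\kappa\Delta T,\qquad T(0,\cdot)=T_0,
\]
with Neumann boundary conditions. Fix $t>0$, put $s=tL^2\ve^{-2}$, and let $L\to\infty$.
\begin{enumerate}
\item For every continuous $J$, in probability,
\[
L^{-\nu}\sum_iJ(i/L)\,e_i(s)\longrightarrow d\int J(x)\,T(t,x)\,dx.
\]
\item If $i_1,\dots,i_n$ are distinct sites with $i_l/L\to x$ for each $l$, then the energies $e_{i_1}(s),\dots,e_{i_n}(s)$ converge in law to independent Gamma variables with shape $d$ and mean $d\,T(t,x)$.
\end{enumerate}
\end{thm}

Since $G$ is arbitrary, heat reservoirs can be made part of the Hamiltonian.

\begin{thm}[Fourier's law]\label{t:fourier}
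There is $a>0$ with the following property. Let $G$ be a path of $L$ sites, with each end joined by one edge to its own complete graph on $L^3$ vertices. Give these two reservoirs the initial temperatures $T_{\rm l}$ and $T_{\rm r}$, and let $0<\ve\le L^{-a}$. Let $j_L$ be the increase of $\sum e_i$ in the right reservoir over the time interval $[0,L^3\ve^{-2}]$, divided by the length of that interval. Then, in probability as $L\to\infty$,
\[
\ve^{-2}L\,j_L\longrightarrow d\kappa\,(T_{\rm l}-T_{\rm r}).
\]
\end{thm}

Thus the thermal conductivity is $d\kappa\ve^2$. The temperature differences are not assumed small.

The results have two limitations. The coupling must vanish polynomially in $L$, with an exponent that we do not optimize, and the case of fixed $\ve$ remains open. The dependence of \eqref{e:H} on the momenta also matters, and we do not treat the quadratic kinetic energy of \cite{DL}. The assumption on $V$, on the other hand, is mild.

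\begin{lem}\label{l:basic}
The flow of \eqref{e:H} is defined for all times for almost every initial condition. Assumption (A1) holds for an open and dense set of $V$, which contains $v(q)v(q')$ for every smooth non-constant $v$.
\end{lem}
\begin{proof}
By \eqref{e:L1}, $\sum e_i$ grows at most exponentially, and $\sqrt{e_i}$ moves with bounded speed while $\sum e_i$ is bounded. Fix a bounded time interval and a compact set of initial conditions. An orbit that reaches $p_i=0$ first spends a time at least $c\sqrt\eta$ in $\{e_i<\eta\}$, for all small $\eta$. At bounded energy this set has volume $O(\eta^d)$. By Liouville's theorem and Fubini, such orbits have volume $O(\eta^{d-1/2})$, hence zero.

Being an asymptotic variance, $\kappa$ is a nonnegative quadratic form in $V$, and it is continuous by \eqref{e:mix}. For $V=v(q)v(q')$, put $c(s)=\overline{v\cdot v\circ\phi^s}$. Then $c'(0)=0$ and
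\[
\kappa=-d\int_0^\infty c''c\,ds=d\int_0^\infty(c')^2\,ds .
\]
This is positive because $c(0)>c(\infty)$. So $\kappa$ vanishes only on a proper closed subspace.
\end{proof}

\begin{convention}
In the proofs $\Lambda=\ve^{-\gamma}$, where $\gamma>0$ is a small number fixed in Section~\ref{s:main}. We assume that $N\le\Lambda$ and that $\ve$ is small. We write $A\lesssim B$ if $A\le C\Lambda^CB$. The constant $C$ may depend on $M$, $V$, $T_\pm$ and the number of derivatives involved, but not on $G$, $\ve$, $\gamma$ or time. Tensors are measured in the operator norm of the product metric. For tensors of a fixed order, the other usual norms differ from it by a power of $N$.
\end{convention}

\subsection{Unstable manifolds with smooth measures}\label{s:standard}
We work on $\cP=S^N\times\R^N\times\R$, with coordinates $(\xi,e,y)$. The auxiliary variable $y$ is explained in Section~\ref{s:cut}. The flow $\phi^s$ acts on $\cP$ and fixes $(e,y)$.

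Let $E^u$ and $E^s$ be the direct sums over the sites of the strong unstable and strong stable bundles. Let $E^{cs}$ be the sum of $E^s$, the directions $X_i$, and $\R^{N+1}$. Everything is block diagonal, so there are $C_0,c>0$, independent of $N$, such that the projections of $T\cP=E^u\oplus E^{cs}$ have norm at most $C_0$ and
\begin{equation}\label{e:hyp}
\|D\phi^{-s}|_{E^u}\|\le C_0e^{-cs},\qquad\|D\phi^s|_{E^{cs}}\|\le C_0,\qquad s\ge0 .
\end{equation}
A subspace has \emph{slope} at most $\beta$ if it is the graph of a linear map $E^u\to E^{cs}$ of norm at most $\beta$.

For a submanifold $W\subset\cP$ with second fundamental form $\II$, put $K_k(W)=\sup\|\nabla^k\II\|$. For $\varphi\in C_c^\infty(W)$, put $[\varphi]_k=\int_W\|\nabla^k\varphi\|$. A \emph{standard family} $\cF$ of slope $\beta$ is a collection of pairs $(W_\alpha,\varphi_\alpha)$, with a measure $\lambda$ on the index set, such that the tangent spaces of the $W_\alpha$ have slope at most $\beta$ and $\sup_\alpha K_k(W_\alpha)\lesssim1$ for each $k$. The densities may change sign. The family represents the measure $\int\varphi_\alpha\,d\mathrm{vol}_{W_\alpha}\,d\lambda(\alpha)$, and we set
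\[
\|\cF\|_k=\int\sum_{j\le k}[\varphi_\alpha]_j\,d\lambda(\alpha).
\]

For every $\beta>0$, the measure $m^N\otimes\delta_{(e,y)}$ is represented by a standard family of slope $\beta$ with $\|\cF\|_k\lesssim1$. To see this, cover $S$ by finitely many smooth foliation charts whose plaques have slope at most $\beta$. A partition of unity and Fubini's theorem represent $m$ by plaques with nonnegative densities. Now take $N$-fold products. A derivative of order $k$ falls on at most $k$ factors, and each remaining factor has total mass one. Hence $\|\cF\|_k\le C_kN^k$.

\subsection{Main contributions}\label{s:contrib}
Write $\partial_{ij}=\partial_i-\partial_j$. The Brownian energy process $\se(t)$ of \cite{GKR,GKRV} is the diffusion on $[0,\infty)^N$ with generator
\begin{equation}\label{e:G}
\cG=\frac\kappa d\sum_{\{i,j\}}\rho^{-1}\partial_{ij}\,\rho\,e_ie_j\,\partial_{ij}
=\frac\kappa d\sum_{\{i,j\}}\Big(e_ie_j\,\partial_{ij}^2+d\,(e_j-e_i)\,\partial_{ij}\Big).
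\end{equation}
We denote its semigroup by $P_t$. Unless stated otherwise, $\se(0)$ has the law of $e(0)$ under $\bP$. Both main theorems follow from a comparison that is valid on every graph.

\begin{thm}\label{t:tech}
There are $\gamma,C,\ve_0>0$ and an integer $k$ with the following property. If $\ve\le\ve_0$, $N\le\ve^{-\gamma}$ and $0\le t\le\ve^{-\gamma}$, then for every smooth $\Phi$ on $[0,\infty)^N$,
\[
\big|\bE\,\Phi(e(t\ve^{-2}))-\bE\,\Phi(\se(t))\big|\le C\ve^\gamma\|\Phi\|_{C^k}.
\]
Here $\|\Phi\|_{C^k}$ is the largest supremum norm of a partial derivative of order at most $k$.
\end{thm}

Standard families come from the work of Dolgopyat and Chernov \cite{Do,CD}. Our scheme for using them out of equilibrium resembles that of \cite{St}. Cone, curvature and distortion bounds hold uniformly in the driving. Finite-time stable and unstable leaves replace invariant ones. Mixing is required only of a reference system, and it is passed to the driven system over a short window of time.

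In \cite{St}, mass on unstable leaves is then coupled along the stable ones. We have to test against \emph{derivatives} of evolved observables, so we pair the two kinds of leaves in Fourier space instead, in the spirit of \cite{FS}. The corrector in Section~\ref{s:avg} follows the perturbed test function method of \cite{PSV}. The idea of finding the drift from the invariant measure is taken from \cite{DL}.

Three things are new: the observation that \eqref{e:H} leads to \eqref{e:G}, loss of memory with constants polynomial in $N$, and the control of small energies, where \eqref{e:L1} is singular, over polynomially long times.

\section{Distortions and loss of memory}\label{s:memory}

\subsection{A regularized flow}\label{s:cut}
Put $\delta=\Lambda^{-4}$ and $\cK=[\delta/2,8\Lambda^2]^N$. Let $\theta(e)$ be a product of one-variable cutoffs, equal to $1$ on $[\delta,4\Lambda^2]^N$ and supported in $\cK$. Let $\chi_0\ge0$ be smooth, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Define
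\[
\omega(e)=\Lambda^8\sum_i\chi_0(e_i/\delta),\qquad\B=\ve\,(\theta\cL_1+\omega\,\partial_y).
\]
Then $\|\B\|_{C^k}\lesssim\ve$ for each $k$. We take $\gamma$ so small that $\|\B\|_{C^1}\to0$ as $\ve\to0$. Let $F^s$ be the flow of $\X+\B$ on $\cP$.

Call $e^0$ \emph{admissible} if $\min_ie_i^0\ge3\delta$ and $\sum_ie^0_i\le\Lambda^2$. Fix such an $e^0$. We write $\E$ for integration against $m^N\otimes\delta_{(e^0,0)}$, and $\E_s[b]=\E[b\circ F^s]$. The variable $y$ is a smooth alarm, which records whether the cutoff may have been felt.

\begin{lem}\label{l:alarm}
Consider an orbit of $F^s$ starting from $(\xi,e^0,0)$. As long as $y<1$, we have $\delta<e_i\le3\Lambda^2$ for all $i$, and $(\xi,e)$ follows the flow of \eqref{e:H}.
\end{lem}
\begin{proof}
While $\theta=1$, the energy $H$ is conserved. Since
\[
\Big|H-\sum e_i\Big|\le\ve N\|V\|_\infty\sum e_i\le\tfrac12\sum e_i,
\]
we get $\sum e_i\le3\Lambda^2$ and $|\dot e_i|\le C\ve\Lambda^3$. So the orbit can leave $[\delta,4\Lambda^2]^N$ only through a face $e_i=\delta$. The descent of $e_i$ from $2\delta$ to $\delta$ takes a time at least $(C\ve\Lambda^7)^{-1}$, during which $\dot y\ge\ve\Lambda^8$. By then $y\ge\Lambda/C>1$, and $y$ never decreases.
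\end{proof}

\subsection{Distortion}
For a subspace $E$ and $E'=DF^sE$, let $A:E\to E'$ be the restriction of $DF^s$. Let $A_\perp:E^\perp\to E'^\perp$ be $DF^s$ followed by the orthogonal projection.

\begin{lem}[Cones]\label{l:cones}
Given $\beta_0\in(0,1]$, there are $\beta,h,C>0$, independent of $N$, such that the following holds for every $E$ of slope at most $\beta$. For $0\le s\le h$, the slope of $E'$ is at most $\beta_0$ and $\|A^{-1}\|,\|A_\perp\|\le C$. For $s=h$, the slope of $E'$ is at most $\beta$, and
\[
\|A^{-1}\|\le\tfrac12,\qquad\|A_\perp\|\,\|A^{-1}\|\le\tfrac12 .
\]
\end{lem}
\begin{proof}
Suppose first that $\B=0$. By \eqref{e:hyp}, slopes are multiplied by at most $C_0^2e^{-cs}$, and $\|A^{-1}\|\le Ce^{-cs}$. A unit vector in $E^\perp$ is congruent modulo $E$ to a vector of bounded length in $E^{cs}$, so $\|A_\perp\|\le C$. With $\beta=\beta_0/(2C_0^2)$ and $h$ large, all the claims hold with room to spare.

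In general, each site solves $\dot\xi_i=X(\xi_i)+O(\|\B\|_{C^0})$, whatever the other sites do. So it stays within $o(1)$ of an orbit of the geodesic flow for a time $h$. The variational equation has coefficient $\nabla\X+\nabla\B$. The propagator of the first term alone is block diagonal, and each block is within $o(1)$ of a derivative of the geodesic flow. The second term changes the propagator by $O(\|\B\|_{C^1})$ in operator norm. The splitting is uniformly continuous in each block. Hence $DF^s$, written in the splitting, is within $o(1)$ of a map that satisfies \eqref{e:hyp}, uniformly in $N$. The claims persist.
\end{proof}

The higher variational equations are linear with the same coefficient, and their forcing terms are polynomial in derivatives of lower order. Consequently
\begin{equation}\label{e:DF}
\|\nabla^kDF^s\|\lesssim1,\qquad0\le s\le h .
\end{equation}

\begin{lem}[Curvature]\label{l:curv}
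Let $W$ have slope at most $\beta$, and suppose that $K_k(W)\lesssim1$ for each $k$. Then $\sup_{s\ge0}K_k(F^sW)\lesssim1$ for each $k$.
\end{lem}
\begin{proof}
Let $F=F^h$ and $W'=FW$, and let $\pi$ and $\pi^\perp$ be the projections onto $TW'$ and its normal bundle. For $v,w\in TW$,
\begin{align*}
\II'(Av,Aw)&=A_\perp\II(v,w)+\pi^\perp\nabla DF(v,w),\\
(\nabla A)(v,w)&=\pi\big(DF\,\II(v,w)+\nabla DF(v,w)\big).
\end{align*}
The derivatives of the projections are given by the second fundamental forms. So the derivatives of order $k$ of $A^{\pm1}$, $A_\perp$ and $\pi^\perp\nabla DF$ involve $\nabla^j\II$ and $\nabla^j\II'$ only for $j<k$.

Differentiate the first identity $k$ times. The only term containing $\nabla^k\II$ has norm at most $\|A_\perp\|\|A^{-1}\|^{k+2}K_k(W)$. Therefore
\[
K_k(W')\le\tfrac12K_k(W)+Q_k ,
\]
where, by \eqref{e:DF}, $Q_k$ is a fixed polynomial in $\Lambda$ and in the numbers $K_j(W),K_j(W')$ with $j<k$. Induction on $k$ bounds $K_k(F^nW)$ uniformly in $n$. A last step of length less than $h$ obeys the same inequality with a constant in place of $\frac12$.
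\end{proof}

\subsection{Image of a standard family}
\begin{lem}\label{l:image}
Let $\cF$ be a standard family of slope $\beta$. For every $s\ge0$, its image $\cF_s$ under $F^s$ is a standard family of slope $\beta_0$, and $\|\cF_s\|_k\lesssim\|\cF\|_k$.
\end{lem}
\begin{proof}
Slopes and curvatures were treated above. In one step a density $\varphi$ becomes $\varphi'=(\varphi/|\det A|)\circ F^{-1}$. The proof of Lemma~\ref{l:curv} shows that the derivatives of $A^{\pm1}$ are $\lesssim1$. The derivatives of $\ln|\det A|$ are traces of products of these, so they are $\lesssim1$ as well. The chain rule and a change of variables give $[\varphi']_0=[\varphi]_0$ and
\[
[\varphi']_k\le2^{-k}[\varphi]_k+C\Lambda^C\sum_{j<k}[\varphi]_j,\qquad k\ge1 .
\]
We conclude by induction on $k$, as before.
\end{proof}

\subsection{Loss of memory}
Let $I$ be a set of at most four sites and let $n=\dim S^I$. Put $r=16d$, so that $r>2n+3$.

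The bundles $E^u$, $E^s$ and $\R X_i$ are continuous and span $TS^I$. Hence there are $c_0\in(0,1)$ and a finite atlas of small charts $x$ on $S^I$, each relatively compact in a larger chart, with the following property. In each chart, every $\zeta\in\R^n\setminus\{0\}$ is of at least one of three types, where $\psi=\zeta\cdot x$ and the inequality holds throughout the chart:
\begin{itemize}
\item[(u)] $\|d\psi|_{E^u}\|\ge c_0\|d\psi\|$;
\item[(s)] $\|d\psi|_{E^s}\|\ge c_0\|d\psi\|$;
\item[(f)] $|X_i\psi|\ge c_0\|d\psi\|$ for some fixed $i\in I$.
\end{itemize}
From now on $\beta_0=c_0/2$. We write $\langle\zeta\rangle=1+|\zeta|$.

\begin{lem}\label{l:osc}
Let $\zeta$ be of type (u) in a chart. Let $b$ be a smooth function on $\cP$ supported over that chart, and let $g\in C^\infty(S^I)$. Then, for all $s\ge0$,
\[
\big|\E\big[g\cdot(b\,e^{\mathrm i\zeta\cdot x})\circ F^s\big]\big|\lesssim\langle\zeta\rangle^{-r}\|g\|_{C^r}\|b\|_{C^r}.
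\]
\end{lem}
\begin{proof}
We may assume $|\zeta|\ge1$. Multiply the initial family of Section~\ref{s:standard} by $g$, and push it forward by Lemma~\ref{l:image}. On a manifold $W$ of the image, the slope bound gives $\|\nabla_W\psi\|\ge\frac14c_0\|d\psi\|\ge c|\zeta|$. Integrate by parts $r$ times along $\nabla_W\psi/\|\nabla_W\psi\|^2$. There are no boundary terms. By the curvature bounds, this vector field and its divergence, together with their derivatives, are $\lesssim|\zeta|^{-1}$.
\end{proof}

The lemma also applies to the uncoupled flow on $S^I$ run backwards. The images of the plaques are then finite-time stable leaves, and type (s) takes the place of type (u). Comparing the two directions of time gives the central estimate.

\begin{prop}\label{p:frozen}
Let $\cD$ be a fixed differential operator of order at most one on $S^I$, with smooth coefficients. If $g\in C^\infty(S^I)$ has $\bar g=0$ and $b=b(e,y)$ is smooth, then
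\[
\big|\E_s[b\,\cD(g\circ\phi^\tau)]\big|\lesssim e^{-\sigma\tau/2}\|b\|_{C^r}\|g\|_{C^r},\qquad s,\tau\ge0 .
\]
\end{prop}
\begin{proof}
Normalize both norms to one. By a partition of unity it suffices to treat $w=\chi\cdot g\circ\phi^\tau$, with $\chi$ supported in one chart. Let $\hat w$ be the Fourier transform of $w$ in that chart. By \eqref{e:mix},
\begin{equation}\label{e:w1}
|\hat w(\zeta)|\le Ce^{-\sigma\tau}\langle\zeta\rangle\qquad\text{for all }\zeta .
\end{equation}
For $\zeta$ of type (s) or (f) we also have $|\hat w(\zeta)|\le C\langle\zeta\rangle^{-r}$. For type (s), this is Lemma~\ref{l:osc} for the reversed flow, because $(g\circ\phi^\tau)\,dm^I$ is the image of $g\,dm^I$ under $\phi^{-\tau}$. For type (f), integrate by parts along $X_i$, which commutes with $\phi^\tau$. The geometric mean of the two bounds is
\begin{equation}\label{e:w2}
|\hat w(\zeta)|\le Ce^{-\sigma\tau/2}\langle\zeta\rangle^{(1-r)/2}\qquad\text{for types (s) and (f)}.
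\end{equation}

Take $\tilde\chi$ supported in the chart and equal to $1$ on the support of $\chi$. Then
\[
\E_s[b\,\cD w]=(2\pi)^{-n}\int\hat w(\zeta)\;\E_s\big[b\,\cD(\tilde\chi e^{\mathrm i\zeta\cdot x})\big]\,d\zeta .
\]
For type (u), the expectation on the right is $\lesssim\langle\zeta\rangle^{1-r}$ by Lemma~\ref{l:osc}, and we use \eqref{e:w1}. For the other types it is $O(\langle\zeta\rangle)$, and we use \eqref{e:w2}. Both integrals converge because $r>2n+3$.
\end{proof}

We now pass from the reference flow to the driven one.

\begin{prop}[Loss of memory]\label{p:memory}
There is $\gamma_1>0$, depending only on $M$, such that for $g\in C^\infty(S^I)$ and smooth $b=b(e,y)$,
\[
\big|\E_s[b\,(g-\bar g)]\big|\lesssim\ve^{\gamma_1}\|b\|_{C^r}\|g\|_{C^r},\qquad s\ge0 .
\]
\end{prop}
\begin{proof}
Assume that $\bar g=0$ and that both norms equal one. By Gronwall's inequality, $\operatorname{dist}(F^\tau z,\phi^\tau z)\lesssim\ve e^{A_0\tau}$, where $A_0>0$ depends only on $M$. Define $\tau_0$ by $e^{A_0\tau_0}=\ve^{-1/2}$, and let $\tau=\min(s,\tau_0)$. Then
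\[
\big|\E_s[bg]-\E_{s-\tau}[b\cdot g\circ\phi^\tau]\big|\lesssim\ve^{1/2}.
\]
If $\tau=s$, the second expectation vanishes. Otherwise it is $\lesssim e^{-\sigma\tau_0/2}=\ve^{\sigma/(4A_0)}$ by Proposition~\ref{p:frozen}.
\end{proof}

\section{Averaging Lemma and the proof of Theorems~\ref{t:tech}, \ref{t:heat} and~\ref{t:fourier}}\label{s:main}

We use the slow time $t=\ve^2s$, and abbreviate $\E^t=\E_{t/\ve^2}$.

\begin{lem}[Averaging Lemma]\label{l:avg}
There is $\gamma_2>0$, depending only on $M$, with the following property. Let $e^0$ be admissible and $t_1\le\Lambda$. Let $\Psi(t,e,y)$ be smooth on $[0,t_1]\times\cK\times\R$ and vanish for $y\ge\frac12$. Then
\[
\Big|\E^{t_1}[\Psi(t_1,\cdot)]-\Psi(0,e^0,0)-\int_0^{t_1}\E^t\big[(\partial_t+\cG+\ve^{-1}\omega\,\partial_y)\Psi\big]\,dt\Big|\lesssim\ve^{\gamma_2}\|\Psi\|_{C^{r+2}} .
\]
\end{lem}

The term $\ve^{-1}\omega\,\partial_y\Psi$ is large. We choose $\Psi$ so that it has a favorable sign.

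\begin{proof}[Proof of Theorem~\ref{t:tech}]
Let $k=2r+4$, and write $t_1$ for the time in the theorem. After an affine change we may assume that $0\le\Phi\le1$ and $\|\Phi\|_{C^k}\le1$. It suffices to bound $\bE\,\Phi(e(t_1\ve^{-2}))$ from below, since the same bound applies to $1-\Phi$.

We first build a barrier at small energies. Let $\ell(u)=4\delta/(\delta+u)$ and $\Phi_0(e)=\sum_i\ell(e_i)$. Since $d\ge2$,
\[
u\ell''+d\,\ell'=\frac{4\delta\,(2u-d\delta-du)}{(\delta+u)^3}\le0,\qquad-u\ell'\le\ell .
\]
Therefore
\[
\cG\ell(e_i)=\frac\kappa d\sum_{j\sim i}\Big(e_j\big(e_i\ell''(e_i)+d\,\ell'(e_i)\big)-d\,e_i\ell'(e_i)\Big)\le\kappa N\ell(e_i).
\]
It follows that
\[
Z(t,e)=\Phi_0(e)+\kappa N\int_0^{t_1-t}P_u\Phi_0(e)\,du
\]
satisfies $(\partial_t+\cG)Z=\cG\Phi_0-\kappa N\Phi_0\le0$. Moreover $Z\ge0$, and $Z\ge1$ whenever $\min_ie_i\le3\delta$. In particular $Z\ge1$ on the support of $\omega$. Since $\ell(u)\le4\delta/u$, Lemma~\ref{l:bep}(b) gives
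\begin{equation}\label{e:Z}
\bE\,Z(0,e(0))\le C\delta N(1+Nt_1)\le C\Lambda^{-1}.
\end{equation}

Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[\frac12,\infty)$. Put
\[
\Psi=\chi(y)\,\big(P_{t_1-t}\Phi-Z\big).
\]
By Lemma~\ref{l:bep}(a), $\|\Psi\|_{C^{r+2}}\lesssim1$. Also
\[
(\partial_t+\cG+\ve^{-1}\omega\,\partial_y)\Psi=-\chi\,(\partial_t+\cG)Z+\ve^{-1}\omega\,\chi'\,(P_{t_1-t}\Phi-Z)\ge0 .
\]
For admissible $e^0$, the Averaging Lemma yields
\[
\E^{t_1}[\chi\,\Phi]\ge\E^{t_1}[\Psi(t_1,\cdot)]\ge P_{t_1}\Phi(e^0)-Z(0,e^0)-C\Lambda^C\ve^{\gamma_2}.
\]
By Lemma~\ref{l:alarm}, only orbits of the Hamiltonian flow contribute to the left side. So it is at most the conditional expectation of $\Phi(e(t_1\ve^{-2}))$ given $e(0)=e^0$.

If $\min_ie^0_i<3\delta$, then $P_{t_1}\Phi(e^0)-Z(0,e^0)\le0$, and the same lower bound on the conditional expectation is trivial. The remaining event $\sum_ie_i(0)>\Lambda^2$ has probability at most $C\Lambda^{-1}$. Integrating over $e^0$ and using \eqref{e:Z},
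\[
\bE\,\Phi(e(t_1\ve^{-2}))\ge\bE\,\Phi(\se(t_1))-C\Lambda^{-1}-C\Lambda^C\ve^{\gamma_2}.
\]
Neither $C$ nor $\gamma_2$ depends on $\gamma$. We now fix $\gamma$ so small that $\Lambda^C\ve^{\gamma_2}\le\Lambda^{-1}$.
\end{proof}

Let $(\Delta_Gu)_i=\sum_{j\sim i}(u_j-u_i)$, and let $T_i(t)$ be the solution of $\dot T=\kappa\Delta_GT$ with $T_i(0)=T_i$.

\begin{cor}\label{c:lln}
In the setting of Theorem~\ref{t:tech}, for all $J_i\in[-1,1]$ and $\eta\ge1$,
\[
\bP\Big(\Big|\sum_iJ_i\big(e_i(t\ve^{-2})-dT_i(t)\big)\Big|>\eta\Big)\le C\eta^{-2}\sum_iJ_i^2+C\ve^\gamma .
\]
\end{cor}
\begin{proof}
Take a smooth $\chi_1:\R\to[0,1]$ that vanishes on $[-\frac12,\frac12]$ and equals $1$ outside $(-1,1)$. Apply Theorem~\ref{t:tech} to $\Phi(e)=\chi_1\big(\eta^{-1}\sum_iJ_i(e_i-dT_i(t))\big)$. Then use Lemma~\ref{l:bep}(c) and Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:heat}]
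Take $a=\max(\nu,3)/\gamma$. For large $L$, Theorem~\ref{t:tech} applies at the slow time $L^2t$. The invariance principle for the reflected random walk shows that $T_i(L^2t)-T(t,i/L)\to0$, uniformly in $i$. Part (1) follows from Corollary~\ref{c:lln}, with $\eta$ a small multiple of $L^\nu$. Part (2) follows from Theorem~\ref{t:tech} and Lemma~\ref{l:lte}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fourier}]
Take $a=4/\gamma$, and let $J$ be the indicator function of the right reservoir. Apply Corollary~\ref{c:lln} at the slow times $0$ and $L^3$, with $\eta$ a small multiple of $L^2$. Since $\sum J_i^2=L^3$, the energy gained by the reservoir is $d\sum_iJ_i(T_i(L^3)-T_i)+o(L^2)$ in probability. By Lemma~\ref{l:res} this equals $d\kappa L^2(T_{\rm l}-T_{\rm r})+o(L^2)$. Divide by $L^3\ve^{-2}$.
\end{proof}

\section{Proof of the Averaging Lemma}\label{s:avg}

\subsection{Outline of the proof}
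In the slow time, the energies have velocity of order $\ve^{-1}$, with zero average over $\xi$. We cancel this term by adding a corrector to $\Psi$. The corrector has very large derivatives, but Proposition~\ref{p:frozen} bounds their expectations. What remains is of order one, and loss of memory lets us replace it by its average. Finally we compute that average. Throughout, $\|\Psi\|_{C^{r+2}}=1$.

\subsection{Corrector step}
By \eqref{e:L1},
\[
\theta\cL_1\Psi=\sum_{(i,j)}b_{ij}f_{ij},\qquad b_{ij}=-\theta\sqrt{e_ie_j}\;\partial_i\Psi,\qquad\|b_{ij}\|_{C^{r+1}}\lesssim1 .
\]
For $R>0$, define the smooth functions
\[
u_{ij}=\int_0^Rf_{ij}\circ\phi^\tau\,d\tau,\qquad U=\sum_{(i,j)}b_{ij}u_{ij}.
\]
Since $\X\Psi=0$ and $\X u_{ij}=f_{ij}\circ\phi^R-f_{ij}$, we have the exact identity
\begin{equation}\label{e:id}
\begin{split}
\frac d{dt}\E^t[\Psi+\ve U]={}&\E^t\big[(\partial_t+\ve^{-1}\omega\,\partial_y)\Psi\big]+\E^t\big[(\theta\cL_1+\omega\,\partial_y)U\big]\\
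&+\ve\,\E^t[\partial_tU]+\ve^{-1}\sum_{(i,j)}\E^t\big[b_{ij}\,f_{ij}\circ\phi^R\big].
\end{split}
\end{equation}
By Proposition~\ref{p:frozen}, $|\E^t[U]|+|\E^t[\partial_tU]|\lesssim1$, uniformly in $R$. The same proposition shows that the last sum tends to zero as $R\to\infty$, uniformly in $t$.

\subsection{Averaging step}
The function $(\theta\cL_1+\omega\,\partial_y)U$ is a sum of $O(N^4)$ terms
\[
b(t,e,y)\int_0^Rg_\tau\,d\tau,\qquad g_\tau=\cD(f_{ij}\circ\phi^\tau).
\]
Here $\|b\|_{C^r}\lesssim1$, and $\cD$ is the identity, multiplication by some $f_{kl}$, or some $Y_{kl}$. Each term involves at most four of the variables $\xi$.

An integration by parts and \eqref{e:mix} give $|\bar g_\tau|\le Ce^{-\sigma\tau}$. Also $\|g_\tau\|_{C^r}\le Ce^{A_1\tau}$, where $A_1>0$ depends only on $M$. Propositions~\ref{p:frozen} and~\ref{p:memory} therefore give two bounds for the same quantity:
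\[
\big|\E^t[b\,(g_\tau-\bar g_\tau)]\big|\lesssim\min\big(e^{-\sigma\tau/2},\,\ve^{\gamma_1}e^{A_1\tau}\big).
\]
The integral of the right side over $\tau\ge0$ is $O(\ve^{\gamma_2})$, with $\gamma_2=\gamma_1\sigma/(2A_1+\sigma)$. Since $\bar u_{ij}=0$, the average of $\omega\,\partial_yU$ vanishes. Thus, uniformly in $R$ and $t$,
\begin{equation}\label{e:av}
\Big|\E^t\big[(\theta\cL_1+\omega\,\partial_y)U\big]-\E^t\big[\theta\,\overline{\cL_1U}\big]\Big|\lesssim\ve^{\gamma_2}.
\end{equation}

\subsection{The effective generator}
The vector field $\cL_1$ is Hamiltonian, so it preserves $\rho\,de\,dm^N$. The part of a divergence taken in the variables $\xi$ has zero average. Therefore
\begin{equation}\label{e:div}
\begin{split}
\overline{\cL_1U}&=\rho^{-1}\sum_k\partial_k\Big(\rho\,\overline{(\cL_1e_k)\,U}\Big)\\
&=\rho^{-1}\sum_{(k,l)}\sum_{(i,j)}\partial_k\Big(\rho\,\theta\sqrt{e_ke_le_ie_j}\;\partial_i\Psi\Big)\,\overline{f_{kl}\,u_{ij}} .
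\end{split}
\end{equation}
We claim that
\begin{equation}\label{e:cov}
\lim_{R\to\infty}\overline{f_{kl}\,u_{ij}}=
\begin{cases}
\kappa/d&\text{if }(k,l)=(i,j),\\
-\kappa/d&\text{if }(k,l)=(j,i),\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The first case is the definition of $\kappa$. For the second, write $V=V(q_i,q_j)$. Then $f_{ji}=\X V-f_{ij}$, and
\[
\overline{\X V\cdot u_{ij}}=-\overline{V\,(f_{ij}\circ\phi^R-f_{ij})}\longrightarrow\overline{V\,X_iV}=0 .
\]
In the third case the two edges share at most one site. The average of $f_{kl}$ over $\xi_k$ is zero, and so is the average of $u_{ij}$ over $\xi_i$. So only the case $k=i$, $l\ne j$ remains. Let $V_1(q_i)$ be the average of $V(q_i,q_j)$ over $\xi_j$. Averaging over $\xi_l$ and $\xi_j$ leaves $\overline{XV_1\cdot(V_1\circ\phi^R-V_1)}$. This tends to zero by \eqref{e:mix}, because $\overline{V_1\,XV_1}=0$. The claim follows.

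Inserting \eqref{e:cov} into \eqref{e:div} gives, uniformly in $(t,e,y)$,
\[
\lim_{R\to\infty}\theta\,\overline{\cL_1U}=\frac\kappa d\,\theta\sum_{\{i,j\}}\rho^{-1}\partial_{ij}\big(\rho\,\theta\,e_ie_j\,\partial_{ij}\Psi\big).
\]
Along our orbits the right side equals $\cG\Psi$. Indeed, if $y\ge1$ both vanish, and if $y<1$ then $\theta=1$ near $e$ by Lemma~\ref{l:alarm}. Integrate \eqref{e:id} over $[0,t_1]$, use \eqref{e:av}, and let $R\to\infty$. Since $t_1\le\Lambda$, this proves the Averaging Lemma.\qed

\appendix

\section{The Brownian energy process}

We use the representation of \cite{GKR,GKRV} by random rotations. For $w=(w_{i\alpha})\in(\R^{2d})^N$, put $e_i=|w_i|^2$. On functions of $e$, the infinitesimal rotation $w_{j\beta}\partial_{w_{i\alpha}}-w_{i\alpha}\partial_{w_{j\beta}}$ acts as $2w_{i\alpha}w_{j\beta}\partial_{ij}$. Its square acts as
\[
4w_{i\alpha}^2w_{j\beta}^2\,\partial_{ij}^2+2(w_{j\beta}^2-w_{i\alpha}^2)\,\partial_{ij}.
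\]
Summing over $\alpha$, $\beta$ and the edges, and multiplying by $\kappa/(4d)$, gives $\cG$.

Let $O_t$ be the Brownian motion on $SO(2dN)$ generated by this sum of squares. The generator is symmetric, so $O_t^{-1}$ has the same law as $O_t$. It also commutes with the orthogonal transformations of each block $w_i$. Hence $\se_i(t)=|(O_tw)_i|^2$ is a Markov process with generator $\cG$. The initial law (A2) is obtained by taking the $w_{i\alpha}$ to be independent centered Gaussians with variances $T_i/2$, independent of $O$.

\begin{lem}\label{l:bep}
The following hold on every graph.
\begin{enumerate}
\item[(a)] As a function of $(t,e)\in[0,\infty)\times\cK$, the $C^k$ norm of $P_t\Phi$ is $\lesssim\|\Phi\|_{C^{2k}}$.
\item[(b)] $\bE\,\se_i(t)^2+\bE\,\se_i(t)^{-1}\le C$.
\item[(c)] $\bE\,\se_i(t)=dT_i(t)$, and $\operatorname{Var}\sum_iJ_i\se_i(t)\le C\sum_iJ_i^2$ for all real $J_i$.
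\end{enumerate}
\end{lem}
\begin{proof}
(a) Write $\tilde\Phi(w)=\Phi(|w_1|^2,\dots,|w_N|^2)$. Then $P_t\Phi(e)$ is the expectation of $\tilde\Phi(O_tw)$ at $w_i=(\sqrt{e_i},0,\dots,0)$. An orthogonal map preserves $|w|$ and the operator norms of all derivatives. This bounds the derivatives in $e$, uniformly in $t$. For the derivatives in $t$, use $\partial_tP_t\Phi=P_t\cG\Phi$.

(b) Given $O_t$, the vector $(O_tw)_i\in\R^{2d}$ is a centered Gaussian whose covariance lies between $T_-/2$ and $T_+/2$. The negative moment is bounded because $2d>2$.

(c) We have $\cG e_i=\kappa(\Delta_Ge)_i$, which gives the mean. Let $J(u)=e^{\kappa u\Delta_G}J$. Then $\sum_iJ_i(t-u)\se_i(u)$ is a martingale in $u\in[0,t]$, with expected quadratic variation
\begin{equation}\label{e:qv}
\frac{2\kappa}d\int_0^t\sum_{\{i,j\}}\big(J_i(t-u)-J_j(t-u)\big)^2\;\bE[\se_i(u)\se_j(u)]\,du .
\end{equation}
Since $\frac d{du}\sum_iJ_i(u)^2=-2\kappa\sum_{\{i,j\}}(J_i(u)-J_j(u))^2$, part (b) bounds \eqref{e:qv} by $C\sum J_i^2$. By independence, the initial value of the martingale has variance at most $C\sum J_i^2$ as well.
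\end{proof}

\begin{lem}\label{l:lte}
In the setting of Theorem~\ref{t:heat}(2), the variables $\se_{i_l}(L^2t)$ converge in law to independent Gamma variables with shape $d$ and mean $d\,T(t,x)$.
\end{lem}
\begin{proof}
Put $t_1=L^2t$, and let $v$ be a unit vector supported on the blocks $i_1,\dots,i_n$. Given $O_{t_1}$, the variable $v\cdot O_{t_1}w$ is a centered Gaussian with variance $\frac12\sum_iT_i|(O_{t_1}^{-1}v)_i|^2$. By the Cram\'er--Wold device, it suffices to show that this variance tends to $\frac12T(t,x)$ in probability.

The variance has the law of $\frac12\sum_iT_i\se_i(t_1)$, where now $\se_i(0)=|v_i|^2$ and the total energy is one. Its mean is $\frac12\sum_i|v_i|^2T_i(t_1)$, which tends to $\frac12T(t,x)$. By the maximum principle for discrete gradients, $|T_i(u)-T_j(u)|\le C/L$ for neighbors $i,j$ and all $u$. In view of \eqref{e:qv}, it is enough to prove
\begin{equation}\label{e:spread}
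\int_0^{t_1}\bE\sum_i\se_i(u)^2\,du=O(L).
\end{equation}

For $1\le p\le L$, let $\mathcal E_p$ be the total energy of the sites with first coordinate $p$, and put $\mathcal S_p=\mathcal E_1+\dots+\mathcal E_p$. For $p<L$ we have $\cG\mathcal S_p=\kappa(\mathcal E_{p+1}-\mathcal E_p)$. The sum of $e_ie_j$ over the edges between the layers $p$ and $p+1$ is at most $\mathcal E_p\mathcal E_{p+1}$. A summation by parts, using $\mathcal S_L=1$, gives
\[
\cG\sum_{p<L}\mathcal S_p(1-\mathcal S_p)\ge2\kappa\Big(1-\frac1d\Big)\sum_p\mathcal E_p^2-\kappa\,(\mathcal E_1+\mathcal E_L).
\]
The sum on the left lies in $[0,L/4]$. The numbers $\bE\,\mathcal E_p(u)$ form the law of a reflected random walk, so they are $O(u^{-1/2}+L^{-1})$. Taking expectations and integrating over $[0,t_1]$ proves \eqref{e:spread}, because $\sum_ie_i^2\le\sum_p\mathcal E_p^2$.
\end{proof}

\section{Discrete heat flow between two reservoirs}

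\begin{lem}\label{l:res}
On the graph of Theorem~\ref{t:fourier}, the sum of $T_i(L^3)-T_i$ over the right reservoir equals $\kappa L^2(T_{\rm l}-T_{\rm r})+O(L)$.
\end{lem}
\begin{proof}
All the $T_i(t)$ stay in $[T_-,T_+]$. Let $i_{\rm l}$ and $i_{\rm r}$ be the vertices of the reservoirs that are joined to the path. Define $J$ to be $0$ on the left reservoir, $1$ on the right one, and $p/(L+1)$ at the $p$th site of the path. Then $\Delta_GJ$ equals $1/(L+1)$ at $i_{\rm l}$, equals $-1/(L+1)$ at $i_{\rm r}$, and vanishes elsewhere. Differentiating $\sum_iJ_iT_i(t)$ gives
\begin{equation}\label{e:res}
\sum_{i\ \rm right}(T_i(t)-T_i)=\frac\kappa{L+1}\int_0^t\big(T_{i_{\rm l}}(u)-T_{i_{\rm r}}(u)\big)\,du+O(L).
\end{equation}
For $t\le L^3$ this is $O(L^2)$, and by conservation the same is true for the left reservoir. So the mean temperature of each reservoir moves by $O(1/L)$.

Let $z$ be the difference between $T_{i_{\rm l}}(t)$ and the mean temperature of the left reservoir. Then $z(0)=0$ and $\dot z=-\kappa L^3z+O(1)$, whence $z=O(L^{-3})$. The same holds on the right. Thus $T_{i_{\rm l}}(u)-T_{i_{\rm r}}(u)=T_{\rm l}-T_{\rm r}+O(1/L)$ for $u\le L^3$. Insert this into \eqref{e:res}.
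\end{proof}

\begin{thebibliography}{99}

\bibitem{BO}
C. Bernardin and S. Olla.
Fourier's law for a microscopic model of heat conduction.
\emph{J. Stat. Phys.}, 121:271--289, 2005.

\bibitem{BGS}
T. Bodineau, I. Gallagher and L. Saint-Raymond.
From hard sphere dynamics to the Stokes--Fourier equations: an $L^2$ analysis of the Boltzmann--Grad limit.
\emph{Ann. PDE}, 3, 2017.

\bibitem{BLR}
F. Bonetto, J. L. Lebowitz and L. Rey-Bellet.
Fourier's law: a challenge to theorists.
In \emph{Mathematical Physics 2000}, pages 128--150. Imperial College Press, 2000.

\bibitem{BK}
J. Bricmont and A. Kupiainen.
Diffusion in energy conserving coupled maps.
\emph{Comm. Math. Phys.}, 321:311--369, 2013.

\bibitem{CLO}
G. Canestrari, C. Liverani and S. Olla.
Heat equation from a deterministic dynamics.
arXiv:2310.13338.

\bibitem{CD}
N. Chernov and D. Dolgopyat.
Brownian Brownian motion. I.
\emph{Mem. Amer. Math. Soc.}, 198(927), 2009.

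\bibitem{DHM}
Y. Deng, Z. Hani and X. Ma.
Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory.
arXiv:2503.01800.

\bibitem{Do}
D. Dolgopyat.
Averaging and invariant measures.
\emph{Mosc. Math. J.}, 5:537--576, 2005.

\bibitem{DL}
D. Dolgopyat and C. Liverani.
Energy transfer in a fast-slow Hamiltonian system.
\emph{Comm. Math. Phys.}, 308:201--225, 2011.

\bibitem{FS}
F. Faure and J. Sj\"ostrand.
Upper bound on the density of Ruelle resonances for Anosov flows.
\emph{Comm. Math. Phys.}, 308:325--364, 2011.

\bibitem{GG}
P. Gaspard and T. Gilbert.
Heat conduction and Fourier's law by consecutive local mixing and thermalization.
\emph{Phys. Rev. Lett.}, 101:020601, 2008.

\bibitem{GK}
C. Giardin\`a and J. Kurchan.
The Fourier law in a momentum-conserving chain.
\emph{J. Stat. Mech.}, P05009, 2005.

\bibitem{GKR}
C. Giardin\`a, J. Kurchan and F. Redig.
Duality and exact correlations for a model of heat conduction.
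\emph{J. Math. Phys.}, 48:033301, 2007.

\bibitem{GKRV}
C. Giardin\`a, J. Kurchan, F. Redig and K. Vafayi.
Duality and hidden symmetries in interacting particle systems.
\emph{J. Stat. Phys.}, 135:25--55, 2009.

\bibitem{KMP}
C. Kipnis, C. Marchioro and E. Presutti.
Heat flow in an exactly solvable model.
\emph{J. Stat. Phys.}, 27:65--74, 1982.

\bibitem{Li}
C. Liverani.
On contact Anosov flows.
\emph{Ann. of Math.}, 159:1275--1312, 2004.

\bibitem{PSV}
G. C. Papanicolaou, D. Stroock and S. R. S. Varadhan.
Martingale approach to some limit theorems.
In \emph{Papers from the Duke Turbulence Conference}. Duke University, 1977.

\bibitem{St}
M. Stenlund.
Non-stationary compositions of Anosov diffeomorphisms.
\emph{Nonlinearity}, 24:2991--3018, 2011.

\end{thebibliography}

\end{document}
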